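# Quasi-isometries for region and sphere intersection graphs, and polynomial Steiner point removal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every region intersection graph over a $K_h$-minor-free graph $X$ is quasi-isometric to a minor of $X$, with constants polynomial in $h$. The same argument solves the Steiner point removal problem in $K_h$-minor-free graphs with distortion polynomial in $h$. We also prove that sphere intersection graphs in $\mathbb R^d$ are quasi-isometric to ball intersection graphs in $\mathbb R^d$.

## 1 Introduction

A *region intersection graph over* a graph $X$ is the intersection graph of a family of connected vertex sets of $X$, called *regions*. Planar graphs $X$ give exactly the string graphs. Lee [19] introduced the general notion and observed that if $X$ has no $H$ minor, then these graphs exclude the 1-subdivision of $H$ as an induced minor. They are the standard source of induced-minor-free classes, though not the only one [5].

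Georgakopoulos and Papasoglu [17] conjectured that graphs excluding a fat minor are quasi-isometric to graphs excluding the same minor. This is false [12], even in a weak form [3]. Davies, Georgakopoulos, Hatzel, and McCarty [11] asked whether it holds for induced minors. The main positive evidence is that string graphs are quasi-isometric to planar graphs, as proved by Davies [10] and by Chang, Conroy, Tan, and Zheng [7]. Our first result extends this to every proper minor-closed class.

**Theorem 1.** *Let $h\ge3$ and let $X$ be a $K_h$-minor-free graph. Every region intersection graph over $X$ is $(160h^7,14h^2)$-quasi-isometric to a minor of $X$.*

Davies [10] announced that versions of his theorem for minor-free graphs would appear in later work. We have not seen that work, and in August 2026 Georgakopoulos and Molinari [16] still treated the statement as unproved. In their terminology, Theorem 1 shows that proper minor-closed classes of finite graphs are coarsely contraction closed.

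Theorem 1 transfers quasi-isometry invariants from minor-free graphs to region intersection graphs. For instance, by a theorem of Distel [13] and Liu [20], region intersection graphs over $K_h$-minor-free graphs have Assouad–Nagata dimension at most 2. The bound on their asymptotic dimension in [2] is $2^{h-2}-1$.

The polynomial dependence on $h$ matters even for ordinary shortest-path metrics. The *Steiner point removal* problem, which goes back to Gupta [18], concerns a connected graph $X$ with positive edge lengths and a set $T$ of terminals. We must partition $V(X)$ into connected sets with one terminal each, contract each set to its terminal, and give each resulting edge $tt'$ the length $\operatorname{dist}_X(t,t')$. The *distortion* is the largest factor by which a distance between terminals increases.

Chen and Tan [8] showed that no constant distortion is possible in general graphs. Chang, Conroy, Le, Milenković, Solomon, and Than [6] achieved distortion $2^{O(h\log h)}$ in $K_h$-minor-free graphs. This is the best previous bound that we know of, and we improve it exponentially.

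**Theorem 2.** *Every instance of Steiner point removal in a $K_h$-minor-free graph has a solution of distortion $O(h^{20})$.*

We have not tried to optimise the exponents. Both theorems come from one partition theorem (Theorem 5). Its proof starts from Andreae's cop strategy [4], as used by Abraham, Gavoille, Gupta, Neiman, and Talwar [1], and from the buffers of [6]. There are two new steps.

First, the buffers of [6] are divided into Voronoi cells, but Voronoi cells need not be connected when distance is measured in regions. Lemma 6 provides a replacement. Second, we choose radii so that each new ball either touches an older piece of the partition or stays well away from it. This is what removes the exponential loss.

We then turn to spheres. The separator conjecture of [11] was proved by Fox and Tidor [15], and the bound on asymptotic dimension in [11] was improved by Liu and Norin [21]. We prove the conjecture of [11] on quasi-isometries.

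**Theorem 3.** *There is a constant $c$ such that, for every $d\ge2$, every intersection graph of spheres in $\mathbb R^d$ is $(c,c)$-quasi-isometric to an intersection graph of balls in $\mathbb R^d$, and conversely.*

It is also asked in [11] whether graphs excluding a minor, or an induced minor, have bounded sphere dimension, at least up to quasi-isometry. Subdivisions of $K_{5,n}$ have no $K_7$ minor, so the next result answers all of these questions negatively.

**Theorem 4.** *For all $c\ge 1$ and $d\ge2$, some subdivision of some $K_{5,n}$ is not $(c,c)$-quasi-isometric to any intersection graph of spheres in $\mathbb R^d$.*

**Paper structure.** Section 2 fixes notation. In Section 3 we prove the partition theorem and Theorem 1. Section 4 proves Theorem 2, and Section 5 proves Theorems 3 and 4. Open problems are in Section 6.

## 2 Preliminaries

All graphs are finite. A vertex set is *connected* if it is non-empty and induces a connected subgraph. Two disjoint sets are *adjacent* if an edge joins them. For a partition $\mathcal S$ of $V(X)$ into connected sets, $X/\mathcal S$ is the minor obtained by contracting each set.

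**Quasi-isometries.** A map $\varphi:V(G)\to V(H)$ is a *$(\Pi,\Sigma)$-quasi-isometry* if every vertex of $H$ is within distance $\Sigma$ of its image and, for all $u,v\in V(G)$,
$$\Pi^{-1}\operatorname{dist}_G(u,v)-\Sigma\le \operatorname{dist}_H(\varphi(u),\varphi(v))\le \Pi\operatorname{dist}_G(u,v)+\Sigma .$$
Quasi-isometries can be composed, with constants depending only on the given ones.

**Region metrics.** A *region system* is a connected graph $X$ with a family of regions such that every vertex and every edge lies inside some region. A *patch* is a connected subset of a region. In particular, the two ends of an edge form a patch.

For a connected set $U$ and $x,y\in U$, let $d_U(x,y)$ be the least $n$ for which there are vertices $x=x_0,\dots,x_n=y$ such that any two consecutive ones lie in a common patch contained in $U$. This is a metric on $U$. If $U'\subseteq U$, then $d_U\le d_{U'}$ on $U'$. We write $d_X$ for $d_{V(X)}$.

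The ball $B_U(x,r)=\{y\in U:d_U(x,y)\le r\}$ is connected, since it contains all the patches used by any such sequence from $x$ with $n\le r$. A *geodesic in $U$* is a sequence $x_0,\dots,x_n$ with $d_U(x_i,x_j)=|i-j|$ for all $i,j$.

## 3 Region intersection graphs

This section is devoted to the following theorem. Similar partitions are called shortcut partitions in [6] and impressions in [10].

**Theorem 5.** *Let $h\ge 3$, and consider a region system on a $K_h$-minor-free graph $X$. There is a partition $\mathcal S$ of $V(X)$ into connected sets, called clusters, such that*

1. *every cluster has $d_X$-diameter less than $160h^7$, and*
2. *any two clusters that meet a common region are at distance at most $14h^2$ in $X/\mathcal S$.*

We begin with two lemmas that hold in every region system. The first distributes a family of patches among existing clusters. It uses the standard cover of $\mathbb Z^k$ by shifted boxes.

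**Lemma 6.** *Let $C,W\subseteq V(X)$ be disjoint. Let $\mathcal P$ be a family of patches contained in $C$, each adjacent to $W$, and put $Z=\bigcup\mathcal P$. Let $f_1,\dots,f_k:C\to\mathbb Z$ each vary by at most 1 on every patch contained in $C$. Then there is a map $g:Z\to W$ such that*

- *$\{u\}\cup g^{-1}(u)$ is connected for every $u\in W$, and*
- *for every $v\in Z$, the vertex $g(v)$ has a neighbour $z\in C$ with $|f_i(v)-f_i(z)|<(k+1)^2$ for all $i$.*

*Proof.* Put $f=(f_1,\dots,f_k)$. For $s\in\{0,\dots,k\}$, partition $\mathbb Z^k$ into the *$s$-boxes*
$$(s,\dots,s)+(k+1)a+\{0,\dots,k\}^k,\qquad a\in\mathbb Z^k.$$
On a patch $P\in\mathcal P$, each $f_i$ takes at most two values, and these are consecutive. They are separated by at most one choice of $s$. So $f(P)$ lies in an $s$-box for some $s$.

For a box $b$, let $Z_b$ be the union of the patches $P\in\mathcal P$ with $f(P)\subseteq b$. These sets cover $Z$, and distinct $s$-boxes give disjoint sets.

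We define $g$ in rounds $s=0,\dots,k$. In round $s$, take an $s$-box $b$, delete from $Z_b$ the vertices treated in earlier rounds, and consider a component $Y$ of what remains. Some patch of $\mathcal P$ inside $Z_b$ meets $Y$. If this patch is contained in $Y$, then $Y$ has a neighbour $u\in W$, and we set $g=u$ on $Y$. Otherwise the patch contains a neighbour $y$ of $Y$ that was treated in an earlier round, and we set $g=g(y)$ on $Y$. The first condition follows.

Every $v\in Z$ is joined to a neighbour $z$ of $g(v)$ by a chain of at most $k+1$ such components, with consecutive ones adjacent. Each $f_i$ varies by at most $k$ on a component and by at most 1 along an edge. The total variation is at most $k(k+1)+k<(k+1)^2$. ∎

The second lemma cuts a thickened geodesic into clusters.

**Lemma 7.** *Let $x_0,\dots,x_n$ be a geodesic in $U$, let $r_0,\dots,r_n\in\{1,\dots,\rho\}$, and put $m=2\rho+1$. Then $K=\bigcup_iB_U(x_i,r_i)$ has a partition into connected sets $S_0,S_1,\dots$ such that consecutive sets are adjacent and*
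$$|d_U(x_0,v)-2jm|\le 2m+\rho\qquad\text{for all }v\in S_j.$$

*Proof.* Let $U_j$ be the union of the balls with $jm\le i<(j+1)m$. Consecutive balls meet, so $K$ and each non-empty $U_j$ are connected. On $U_j$, the function $d_U(x_0,\cdot)$ takes values in $[jm-\rho,\,(j+1)m-1+\rho]$. Hence $U_j$ and $U_{j'}$ are disjoint and non-adjacent when $|j-j'|\ge2$.

Start with the non-empty sets $S_j=U_{2j}$, and add each component of the rest of $K$ to one of these sets that is adjacent to it. Then $S_j\subseteq U_{2j-1}\cup U_{2j}\cup U_{2j+1}$, which gives the inequality. It also shows that non-consecutive sets are non-adjacent. As $K$ is connected, consecutive sets are adjacent. ∎

**The construction.** Let $X$ be as in Theorem 5, and set
$$w=(h-1)^2,\quad q=(2w+1)^2,\quad \delta=(h-2)q,\quad \gamma=2\delta+1,\quad \rho=w\gamma+1,\quad m=2\rho+1.$$
Note that $\delta\le\rho$ and $m<16h^7$.

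We assign the vertices to clusters recursively. Each cluster belongs to a *strand*, and each strand belongs to a *group*. We identify strands and groups with their vertex sets, and compare their ages by their times of creation.

Each *call* of the recursion receives a component $C$ of the unassigned vertices, starting with $C=V(X)$. It assigns some vertices of $C$ and makes one child call for each component of the remainder. A *branch* is a root-to-leaf path in the tree of calls. We refer to a call by its set $C$.

For a strand or group $A$, let $N_C(A)$ be the set of vertices of $C$ with a neighbour in $A\setminus C$. The call *sees* $A$ if $N_C(A)\ne\emptyset$. All neighbours of $C$ outside $C$ were assigned by proper ancestors of the call, so $N_C(A)$ does not change once the call has started. The call *loses* a group if its parent sees that group and it does not.

*Build step.* Suppose that $C$ loses no group. Choose a group $Y$ and a geodesic $x_0,\dots,x_n$ in $C$ as follows.

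- If the groups seen by $C$ are pairwise adjacent, create a new group $Y$. Let $n=0$ and let $x_0\in C$ be arbitrary.
- Otherwise, let $Y$ be the youngest group seen by $C$, and let $Y'$ be another group seen by $C$ that is not adjacent to $Y$. (Lemma 8 shows that it exists.) Take a geodesic with $x_0\in N_C(Y)$ and $x_n\in N_C(Y')$.

For each $i$, choose $r_i\in\{1,\dots,\rho\}$ so that
$$d_C(x_i,N_C(A))\notin(r_i,\,r_i+\gamma]\quad\text{for every strand $A$ seen by $C$.}\tag{1}$$
By Lemma 8 there are at most $w$ such strands, so one of the values $1,1+\gamma,\dots,1+w\gamma$ works.

Add a new strand to $Y$. Its *domain* is $C$, its *origin* is $x_0$, and its initial vertex set is its *core* $\bigcup_iB_C(x_i,r_i)$. Divide the core into clusters by Lemma 7. For a strand $A$ with domain $U$ and origin $x_0$, we write $p_A=d_U(x_0,\cdot)$.

*Buffer step.* Suppose that $C$ loses a group, and let $Y$ be the oldest group it loses. Let $\mathcal A$ be the set of strands seen by $C$ whose groups are younger than $Y$. Apply Lemma 6 to $W=\bigcup\mathcal A$, the family of all patches in $C$ adjacent to $W$, and the at most $2w$ functions
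$$p_A\quad\text{and}\quad d_C(\,\cdot\,,N_C(A)),\qquad A\in\mathcal A .$$
Add each $v\in Z$ to the cluster of $g(v)$.

If a buffer step assigns nothing, then its only child loses no group and performs a build step. So the recursion terminates, with a partition $\mathcal S$ into connected clusters.

A call adds vertices only to strands and groups that it sees or creates. Therefore
$$\text{if a call sees a strand or group, then its parent sees it or creates it.}\tag{2}$$
In particular, everything a call sees was created by its ancestors, and every strand stays inside its domain.

**Lemma 8.** *The construction is well defined and has the following properties.*

*(a) Groups are connected. Any two groups seen by a call are adjacent, unless one of them is the youngest group it sees. Each call sees at most $h-1$ groups.*

*(b) Consider a branch through the call that creates a group $Y$. On this branch, $Y$ receives at most $h-1$ strands and is enlarged by at most $h-2$ buffer steps. No older group receives a new strand on this branch after $Y$ is created.*

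*(c) For each call, at most $w$ strands are created by its proper ancestors and belong to groups that it sees.*

*Proof.* We use induction along the recursion. Both steps keep groups connected. The adjacency statement in (a) is preserved by (2), because a group is created only when all the groups seen are pairwise adjacent.

Pairwise adjacent groups seen by $C$, together with $C$ itself, form a clique minor. So there are at most $h-2$ of them. This completes (a). It also shows that the set $\mathcal O$ of groups seen by the call creating $Y$ has size at most $h-2$.

By (2), every group older than $Y$ that is seen later on the branch lies in $\mathcal O$. Each strand of $Y$ after the first makes $Y$ adjacent to a further member of $\mathcal O$. Each buffer step enlarging $Y$ loses a member of $\mathcal O$, and a group is lost at most once on a branch.

An older group could receive a new strand only as the youngest group seen by some call. All groups seen by that call would lie in $\mathcal O$ and so be pairwise adjacent, and the call would create a new group instead. This proves (b). Finally, (c) follows from (a) and (b). ∎

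Next we bound how far the buffer steps extend a strand. From now on, strands and clusters have their final vertex sets.

**Lemma 9.** *Let $A$ be a strand with domain $U$ and core $K$, and let $v\in A$.*

*(a) The cluster of $v$ contains a vertex $u\in K$ with $|p_A(u)-p_A(v)|\le\delta$.*

*(b) $d_U(v,K)\le\delta$.*

*(c) If $C$ is a proper descendant of the call creating $A$ and $v\in C$, then $C$ sees $A$ and $d_C(v,N_C(A))\le\delta$.*

*Proof.* Suppose that $v$ was assigned in the buffer step of a call $C'$. Let $z$ be the neighbour of $g(v)$ given by Lemma 6. Then $z\in N_{C'}(A)$, and the two functions associated with $A$ give
$$|p_A(v)-p_A(g(v))|\le q,\qquad d_{C'}(v,N_{C'}(A))\le q-1.$$

The vertex $g(v)$ lies in the cluster of $v$ and was assigned by a proper ancestor of $C'$. By Lemma 8(b), repeatedly passing from $v$ to $g(v)$ reaches the core in at most $h-2$ moves. This proves (a).

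By the second inequality, some $v'\in A\setminus C'$ has a neighbour in $C'$ at $d_{C'}$-distance at most $q-1$ from $v$. Again $v'$ was assigned by a proper ancestor of $C'$, and $d_U(v,v')\le q$. Repeatedly passing from $v$ to $v'$ proves (b).

For (c), make the same moves until $v'\notin C$. This must happen, since $C\cap K=\emptyset$. While the current vertex lies in $C$, the call $C'$ that assigned it is $C$ or a descendant of $C$. So each move but the last has $d_C$-length at most $q$, and the last one reaches $N_C(A)$ within $d_C$-distance $q-1$. ∎

Write $\operatorname{hop}(x,y)$ for the distance in $X/\mathcal S$ between the clusters of $x$ and $y$.

**Lemma 10.** *Every cluster has $d_X$-diameter at most $10m$. If $x,y$ lie in a strand with domain $U$ and $d_U(x,y)<2m$, then $\operatorname{hop}(x,y)\le3$.*

*Proof.* Let $v$ lie in the $j$-th cluster of a strand $A$ with domain $U$. Lemmas 7 and 9(a) give $|p_A(v)-2jm|\le3m$. By Lemma 9(b), $d_U(v,x_i)\le\delta+\rho\le m$ for some vertex $x_i$ of the geodesic of $A$. Hence $|i-2jm|\le4m$. Two vertices of this cluster are therefore at distance at most $m+8m+m$.

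If $x$ and $y$ lie in clusters $j$ and $j'$ of $A$, then $2m|j-j'|\le d_U(x,y)+6m<8m$. So $|j-j'|\le3$, and consecutive clusters are adjacent. ∎

The *top strand* of a patch $P$ is the oldest strand that meets $P$. The domain of this strand contains $P$. Indeed, otherwise $P$ would contain a neighbour of the domain outside the domain, and that vertex belongs to an older strand.

The next lemma is where (1) is used.

**Lemma 11.** *Let $P$ be a patch with top strand $A$, and let $P'$ be a component of $P\setminus A$ with top strand $A'$. For every $x\in P'\cap A'$ there is a vertex $y\in P\cap A$ with $\operatorname{hop}(x,y)\le7$.*

*Proof.* Let $U$ and $C$ be the domains of $A$ and $A'$. Both contain $P'$, and $A$ is older than $A'$. So the call creating $A'$ is a proper descendant of the call creating $A$, and $C\subseteq U$.

Choose $y\in P\cap A$ with a neighbour in $P'$. If $y\notin C$, then $P'$ meets $N_C(A)$. If $y\in C$, then $P'\cup\{y\}$ is a patch in $C$, and Lemma 9(c) applies to $y$. In both cases $C$ sees $A$ and
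$$d_C(x,N_C(A))\le\delta+1.$$

By Lemma 9(b), one of the balls $B_C(x_i,r_i)$ in the core of $A'$ satisfies $d_C(x_i,x)\le r_i+\delta$. Thus $d_C(x_i,N_C(A))\le r_i+\gamma$. By (1), this distance is in fact at most $r_i$. So the ball contains a vertex $x'$ with a neighbour $y'\in A$.

Now $d_C(x,x')\le\delta+2\rho$. Since $x$ and $y$ lie in the patch $P\subseteq U$, we also have $d_U(y,y')\le\delta+2\rho+2$. Both bounds are less than $2m$. Lemma 10 gives
$$\operatorname{hop}(x,y)\le\operatorname{hop}(x,x')+1+\operatorname{hop}(y',y)\le7.\qquad∎$$

The buffer steps ensure that Lemma 11 is needed only a bounded number of times.

**Lemma 12.** *Let $P_0,\dots,P_n$ be patches with top strands $A_0,\dots,A_n$, where each $P_{i+1}$ is a component of $P_i\setminus A_i$. Then $n\le w$.*

*Proof.* The strands $A_0,\dots,A_n$ are created in this order on one branch. By Lemma 8(c), it suffices to show that for every $i<n$, the call creating $A_n$ sees the group $Y$ of $A_i$.

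Suppose that it does not. Every child of the call creating $A_i$ sees $Y$. So some call $C$ strictly between the calls creating $A_i$ and $A_n$ loses $Y$, and performs a buffer step.

Let $Q$ be the component of $P_i\cap C$ containing $P_n$. By (2), no vertex of $C$ is ever assigned to $Y$. Since $P_i$ meets $A_i\subseteq Y$, we have $P_i\not\subseteq C$. Hence $Q$ has a neighbour in $P_i\setminus C$.

The strand $A$ of this neighbour is seen by $C$, so it does not belong to $Y$. It meets $P_i$, so it is younger than $A_i$. By Lemma 8(b), its group is younger than $Y$. Therefore $A\in\mathcal A$ in the buffer step of $C$, and that step assigns all of the patch $Q$. This is impossible, because $P_n\subseteq Q$ lies in the domain of $A_n$. ∎

We can now finish both proofs.

*Proof of Theorem 5.* The first condition follows from Lemma 10, since $10m<160h^7$.

For the second, let $P_0$ be a region with top strand $A_0$, and let $v\in P_0$. While $v\notin A_i$, let $P_{i+1}$ be the component of $P_i\setminus A_i$ containing $v$, and let $A_{i+1}$ be its top strand. By Lemma 12 this stops within $w$ steps. By Lemma 11, some $y\in P_0\cap A_0$ has $\operatorname{hop}(v,y)\le7w$.

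By Lemma 10, $\operatorname{hop}(y,y')\le 3$ for all $y,y'\in P_0\cap A_0$. So any two clusters meeting $P_0$ are at distance at most $14w+3\le14h^2$. ∎

*Proof of Theorem 1.* Let $G$ be represented by regions $R_v$ of $X$. Delete every vertex and edge of $X$ that lies inside no region. The components of $G$ and $X$ now correspond, so we may assume that both are connected.

Take $\mathcal S$ from Theorem 5 and put $H=X/\mathcal S$. Choose $x_v\in R_v$ for each $v$, and let $\varphi(v)$ be its cluster. Every cluster meets some region $R_v$, so it lies within distance $14h^2$ of $\varphi(v)$.

Let $\ell=\operatorname{dist}_H(\varphi(u),\varphi(v))$. Following the regions of a shortest path in $G$ gives $\ell\le14h^2(\operatorname{dist}_G(u,v)+1)$. Following the clusters of a shortest path in $H$ gives
$$\operatorname{dist}_G(u,v)\le d_X(x_u,x_v)+1\le160h^7(\ell+1).\qquad∎$$

## 4 Steiner point removal

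Filtser [14] reduced Steiner point removal to finding suitable partitions at every scale, and [6] uses a version of his reduction. Since regions may have different sizes, a single application of Theorem 5 handles all scales.

*Proof of Theorem 2.* We may assume that $h\ge 3$. Put $D=160h^7$, $\tau=14h^2+1$, $M=D\tau$, and $N=10M$.

At the cost of a factor of 2, we may take the edge lengths to be rational. After scaling and subdividing, all edges have length 1 and distinct terminals are at distance at least $N$. Subdividing creates no $K_h$ minor, and a solution for the subdivision restricts to a solution for the original graph with the same distortion.

Let $f(v)=\max\{\operatorname{dist}(v,T),N\}$, which is a 1-Lipschitz function. For each vertex $v$, take the ball of radius $f(v)/N\ge1$ around $v$ as a region. If $x$ and $y$ lie in a common region, then $\operatorname{dist}(x,y)\le3f(x)/N$. By induction on $n$,
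$$d_X(x,y)\le n\le M\quad\Longrightarrow\quad \operatorname{dist}(x,y)\le 5nf(x)/N\le f(x)/2.\tag{3}$$

Let $\mathcal S$ be given by Theorem 5. By (3), distinct terminals lie in distinct clusters. Give each cluster $S$ the weight $f(S)=\max_{v\in S}f(v)$. The weight of a walk in $X/\mathcal S$ is the sum of the weights of its clusters, counted with multiplicity.

If $\operatorname{dist}(x,y)\le f(x)/N$, then the clusters of $x$ and $y$ are joined by a walk with at most $\tau$ clusters. By (3), its weight is at most $2\tau f(x)$.

For arbitrary $x$ and $y$, follow a shortest path, advancing from the current vertex $z$ by $\lfloor f(z)/N\rfloor\ge f(z)/(2N)$ edges, except in the last step. With $\beta=6\tau N$, this joins the clusters of $x$ and $y$ by a walk of weight at most
$$\beta\,(\operatorname{dist}(x,y)+f(x)).\tag{4}$$

Take a spanning forest of $X/\mathcal S$ consisting of minimum-weight paths to the set of clusters containing terminals. Its trees define a partition of $V(X)$ into connected sets with one terminal each. Let $t(S)$ be the terminal assigned to $S$.

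By (4), the forest path from $S$ has weight at most $2\beta f(S)$. By (3), crossing a cluster $S'$ and one further edge covers distance at most $5Df(S')/N$. So every vertex of $S$ is within distance $10D\beta f(S)/N=60Mf(S)$ of $t(S)$. For adjacent clusters $S,S'$, it follows that
$$\operatorname{dist}(t(S),t(S'))\le61M\,(f(S)+f(S')).$$

Finally, let $t,t'$ be distinct terminals. Since $f(t)=N\le\operatorname{dist}(t,t')$, (4) gives a walk between their clusters of weight at most $2\beta\operatorname{dist}(t,t')$. Replacing each cluster $S$ by $t(S)$ gives a walk in the contracted graph of length at most $244M\beta\operatorname{dist}(t,t')$. As $M\beta=O(h^{20})$, the theorem follows. ∎

## 5 Sphere graphs and ball graphs

We work in $\mathbb S^d=\mathbb R^d\cup\{\infty\}$ with $d\ge2$. A *cap* is the closure of one side of a sphere. A cap in a finite family is *exposed* if some point of its boundary lies in no other cap of the family. It then has infinitely many such points.

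The plan is to split a sphere graph into pieces that resemble intersection graphs of caps, and to glue the pieces together at exposed caps. We first show how to create exposed caps.

**Lemma 13.** *Let $\mathcal B$ be a finite family of caps with intersection graph $\Gamma$. Each cap can be replaced by a finite non-empty family of caps contained in it, so that*

- *the replacements of each cap have an intersection graph of diameter at most 2,*
- *any two intersecting caps have intersecting replacements, and*
- *every cap is within distance 2 in $\Gamma$ of a cap with an exposed replacement.*

*Proof.* Fix a witness point in each non-empty intersection of two caps. Let $I$ be a maximal set of caps at pairwise distance at least 3 in $\Gamma$. In each $B\in I$, choose a point $p_B$ that is not a witness and lies on the boundary of no cap. Each cap contains at most one of these points. We keep the caps that contain none.

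Suppose that a cap $F$ contains $p_B$. Send $p_B$ to $\infty$ by a Möbius transformation, so that $F$ is the complement of an open ball with centre $o$. For a finite point $a\in F$, the balls whose nearest point to $o$ is $a$ lie in $F$. As their radius grows, they exhaust an open half-space with normal $a-o$.

Take one such ball for each witness $a\in F$. Take one more for an extra point $a_0\in F$, chosen so that $a_0-o$ is parallel to none of the other normals. If the radii are large enough, the extra ball meets all the others. These balls replace $F$.

Now no cap contains any point $p_B$. For each $B\in I$, all caps are therefore bounded when $p_B=\infty$, and we can enlarge the extra ball of $B$ until it is exposed. It stays inside $B$, and the members of $I$ are disjoint, so these enlargements do not interfere. ∎

Let $G$ be a connected intersection graph of spheres. Fix a root $r$, and call $\operatorname{dist}(r,v)$ the *depth* of $v$. A *cone* is a component of the subgraph induced by the vertices of depth at least $i$, for some $i\ge0$. Its *base* is its set of vertices of depth $i$. Bases are the parts of the familiar layering partition; see [9].

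A cone is *narrow* if any two vertices of its base are at distance at most 8 in $G$. The narrow cones form a tree under inclusion, with root $V(G)$. For a narrow cone $C$, let $V_C$ be $C$ minus its children in this tree, and let $U_C$ be the set of vertices within distance 5 of $V_C$.

The sets $V_C$ partition $V(G)$, and $V_C$ contains the base of $C$. Every edge either lies inside some $V_C$ or joins some $V_C$ to the base of a child of $C$.

**Lemma 14.** *For every narrow cone $C$, we can choose a cap $B_\sigma$ bounded by each sphere $\sigma\in U_C$ so that $B_\sigma\cap B_{\sigma'}\ne\emptyset$ implies $\operatorname{dist}_G(\sigma,\sigma')\le8$.*

*Proof.* Fix $\sigma\in U_C$, of depth $i$. We claim that all vertices of $V_C$ at distance at least 4 from $\sigma$ lie in one component of $G-N[\sigma]$.

We may assume that one of them, say $x$, lies in a component $K$ with $r\notin K$. Every path from $K$ to $r$ meets $N[\sigma]$, whose vertices have depths between $i-1$ and $i+1$. So $x$ has depth at least $i+2$. Let $C'$ be the cone containing $x$ whose base has depth $i+2$. Then $C'\subseteq K$, and every vertex of its base is within distance 4 of $\sigma$. Thus $C'$ is narrow. Since $C$ is the smallest narrow cone containing $x$, we get $V_C\subseteq C'\subseteq K$. This proves the claim.

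Consequently, the spheres of $U_C$ at distance at least 9 from $\sigma$ also lie in one component of $G-N[\sigma]$. Spheres are connected, so these all lie strictly on one side of $\sigma$. Let $B_\sigma$ be the cap on the other side. If two caps meet, then the boundary of one meets the other, and the lemma follows. ∎

*Proof of Theorem 3.* We may treat each component of $G$ separately. For each narrow cone $C$, apply Lemma 13 to the caps from Lemma 14, and call the resulting family $\mathcal B_C$. We say that the replacements of $B_\sigma$ lie *over* $\sigma$.

For each child $C'$ of $C$, fix an edge $u_0v_0$ from $V_C$ to the base of $C'$. Choose an exposed cap of $\mathcal B_C$ at bounded distance from the caps over $u_0$, and an exposed cap of $\mathcal B_{C'}$ at bounded distance from the caps over $v_0$. Let $H$ be the disjoint union of the intersection graphs of the families $\mathcal B_C$, with a new edge between each such pair of exposed caps.

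We first show that $H$ is an intersection graph of balls. At each end of each new edge, place a small auxiliary cap externally tangent to the chosen exposed cap. Within each family, we can choose the auxiliary caps to be pairwise disjoint and to meet no other cap. Place one spare auxiliary cap in the root family.

Now work upwards in the tree of narrow cones. Let $E$ and $E'$ be the auxiliary caps of a new edge, in the parent and the child respectively. Take a Möbius transformation that maps the closure of $\mathbb S^d\setminus E'$ onto $E$ and matches the two points of tangency. Apply it to the whole configuration already assembled for the child. This creates exactly the required new intersection. At the end, send an interior point of the spare cap to $\infty$. All caps representing vertices of $H$ become balls in $\mathbb R^d$.

Let $\psi:V(H)\to V(G)$ send each cap to the sphere that it lies over. Let $\varphi$ send each $v\in V_C$ to a cap of $\mathcal B_C$ over $v$. Then $\psi\circ\varphi$ is the identity. By Lemma 14, $\psi$ maps adjacent vertices to vertices at bounded distance.

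The map $\varphi$ has the same property. For an edge inside some $V_C$, this follows from Lemma 13. For an edge $uv$ from $V_C$ to the base of a child $C'$, we have $\operatorname{dist}(v,v_0)\le8$ and $\operatorname{dist}(u,u_0)\le10$. The corresponding shortest paths lie in $U_{C'}$ and $U_C$, so they give a path of bounded length in $H$ through the new edge.

Finally, every vertex of $H$ is at bounded distance from the image of $\varphi$, by the definition of $U_C$. So $\varphi$ is a quasi-isometry, and all the bounds used are absolute.

For the converse, keep one copy of each inclusion-maximal ball, and send every ball to a maximal ball containing it. This is a $(1,2)$-quasi-isometry. Two maximal balls meet if and only if their boundary spheres do. ∎

For Theorem 4 we need one more geometric fact. An *$L$-chain* is a connected union of at most $L$ balls in $\mathbb R^d$. We write $B(p,s)$ for the Euclidean ball with centre $p$ and radius $s>0$.

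**Lemma 15.** *For every $L$ there is a $K$ such that, of any three pairwise disjoint $L$-chains meeting a ball $B(p,s)$, at least one is contained in $B(p,Ks)$.*

*Proof.* Put $\lambda=7(2L+1)$ and $K=\lambda^{3L+1}$, and suppose that all three chains leave $B(p,Ks)$. For some $j\in\{0,\dots,3L\}$, none of their balls has radius in $(\lambda^js,\lambda^{j+1}s]$. Put $s'=(2L+1)\lambda^js$.

A chain cannot get from $B(p,s)$ to the outside of $B(p,s')$ using only balls of radius at most $\lambda^js$. So each chain has a ball of radius greater than $7s'$ that meets $B(p,s')$. Shrink these three balls to radius $7s'$ so that they still meet $B(p,s')$.

Their centres lie in $B(p,8s')$ and are pairwise more than $14s'$ apart. But among any three points of $B(p,8s')$, two are at distance at most $8\sqrt3\,s'<14s'$. ∎

*Proof of Theorem 4.* By Theorem 3, it suffices to rule out $(c,c)$-quasi-isometries to intersection graphs of balls in $\mathbb R^d$, for every integer $c\ge 1$. Put $\ell=c(5c+1)+1$.

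Let $G$ be obtained from $K_{5,n}$, with parts $\{a_1,\dots,a_5\}$ and $\{b_1,\dots,b_n\}$, by replacing each edge with a path of length $2\ell$. Let $M_j$ be the subgraph induced by the vertices within distance $\ell$ of $b_j$. Let $T_{ij}$ be the half of the $a_i$–$b_j$ path that contains $a_i$.

Suppose that $\varphi$ is such a quasi-isometry. For each edge of $G$, join the images of its ends by a path of length at most $2c$. For a connected subgraph $F$ with at least one edge, let $\widehat F$ be the union of the balls on the paths chosen for its edges.

If $\operatorname{dist}_G(F,F')\ge\ell$, then $\widehat F$ and $\widehat{F'}$ are disjoint. If $F$ has at most $6\ell$ edges, then $\widehat F$ is an $L$-chain for $L=6\ell(2c+1)$. Take $K$ from Lemma 15.

Let $s_j$ be the diameter of $\widehat M_j$, and choose $p_j\in\widehat M_j$. The five disjoint chains $\widehat T_{ij}$ meet $B(p_j,s_j)$, so at least three of them lie in $B(p_j,Ks_j)$. After relabelling, there is a set $J$ of at least $n/10$ indices $j$ for which the balls $\varphi(a_1),\varphi(a_2),\varphi(a_3)$ lie in $B(p_j,Ks_j)$.

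Fix a point $p\in\varphi(a_1)$. For $j\in J$, the set $\widehat M_j$ lies in $B(p,(K+1)s_j)$ and contains a ball of radius at least $s_j/(2L)$. These sets are disjoint. Comparing volumes shows that each interval $[s,2s]$ contains $s_j$ for only $O_{c,d}(1)$ indices $j\in J$. So for large $n$ there are distinct $j_0,j_1,j_2,j_3\in J$ with $s_{j_i}>2K^2s_{j_0}$ for $i=1,2,3$.

The three chains $\widehat M_{j_i}\cup\widehat T_{ij_i}$ are pairwise disjoint and meet $B(p_{j_0},Ks_{j_0})$. Each has too large a diameter to lie in $B(p_{j_0},K^2s_{j_0})$. This contradicts Lemma 15. ∎

## 6 Final remarks and open problems

We have not settled whether all graphs excluding an induced minor are quasi-isometric to minor-free graphs. Theorem 1 does reduce that question to the following one. Indeed, the sets below define a region intersection graph lying between $G$ and its $r$-th power.

**Problem 16.** Is there, for every graph $H$, an integer $r$ with the following property? For every graph $G$ with no induced $H$ minor, there are connected sets $(R_v:v\in V(G))$ in some $H$-minor-free graph such that $R_u$ and $R_v$ meet whenever $uv\in E(G)$, and are disjoint whenever $\operatorname{dist}_G(u,v)>r$.

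Some dependence on $h$ is necessary in Theorem 5. Otherwise the argument of Section 4 would contradict the lower bound of Chen and Tan [8]. We do not know whether the dependence has to be polynomial.

**Problem 17.** Do Theorems 2 and 5 hold with bounds polylogarithmic in $h$?
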